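\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\title[Diagonal equations of differing degrees]{The Hasse principle for diagonal equations of differing degrees near the square root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\B#1{\mathbf{#1}}
\def\F#1{\mathfrak{#1}}
\def\cal#1{\mathcal{#1}}
\def\ba{\bm{\alpha}}
\def\bb{\bm{\beta}}
\def\bg{\bm{\gamma}}
\def\bt{\bm{\theta}}
\def\D{\,\mathrm{d}}
\def\eps{\varepsilon}
\def\En{\mathrm{H}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove the smooth Hasse principle, with a lower bound of the expected order for the number of solutions, for highly non-singular systems of diagonal equations of degrees at most $k$ in $2K+O(k^4\log k)$ variables. Here $K$ is the total degree, and each degree may occur any number of times. The square root barrier is thus reached up to a term independent of the number of equations.
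\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the system
\begin{align}\label{sys}
 \sum_{j=1}^s c^{(l)}_{i,j}x_j^l=0 \qquad (1\le i\le r_l,\ 1\le l\le k)
\end{align}
with integer coefficients and arbitrary multiplicities $r_l\ge0$. Its total degree is $K=r_1+2r_2+\dots+kr_k\ge1$. One expects about $P^{s-K}$ solutions of height at most $P$, while a product of $s$ Weyl sums typically has size $P^{s/2}$. An argument that bounds the minor arcs in absolute value therefore needs $s\ge 2K+1$.

This square root barrier has been reached only for special patterns of degrees. For quadratic systems it goes back to Cook \cite{Cook}, and for cubic systems it is due to Br\"udern and Wooley \cite{BW}. Brandes and Parsell \cite{BP} treat superpositions of Vinogradov systems, for which sharp mean values are known \cite{BDG,W19}, and Wooley \cite{W26} has recently obtained the sharp mean value for the degrees $2,\dots,k$. For mixed quadratic and cubic systems, the barrier was attained by Wooley \cite{W15} when $r_2=r_3=1$, and by Brandes and Wooley \cite{BrW} when $r_2\ge3r_3$. Brandes \cite{B} needs $6r_3+\lfloor 14r_2/3\rfloor+1$ variables when $r_3\ge2r_2$. For general patterns the known bounds exceed $2K$ by an amount that grows with the number of equations. Even the new linear bounds in Waring's problem, due to Chow and Dietmann \cite{CD} and Davidson \cite{Dav}, spend nearly $7k$ variables on an equation of large degree $k$. We show that a bounded excess suffices for every pattern.

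Let $N(P)$ be the number of integral $\B x\in[-P,P]^s$ that solve \eqref{sys}. We call the system \emph{highly non-singular} if, for each $l$, any $r_l$ or fewer columns of the matrix $(c^{(l)}_{i,j})$ are linearly independent. We assume $k\ge2$, as we may, and put
\begin{align*}
 k_*=\tfrac12k(k+1),\qquad w=\lceil 2k_*^2\log(6kk_*)\rceil+k_*+1.
\end{align*}

\begin{thm}\label{main}
Suppose that $s\ge2K+2w$ and that \eqref{sys} is highly non-singular. If the system has a non-singular solution over $\R$ and over every $\Q_p$, then $N(P)\gg P^{s-K}$.
\end{thm}

For example, $r_4$ quartic and $r_7$ septic equations can be handled in $8r_4+14r_7+O(1)$ variables, whatever the ratio of $r_4$ to $r_7$. Behind the theorem lies a mean value estimate of the conjectured strength, valid on a positive proportion of the box. Write $\B F(\B x)$ for the vector of all the forms in \eqref{sys}.

\begin{thm}\label{dense}
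Suppose that $s\ge K+w$ and that \eqref{sys} is highly non-singular. Then there is a set $\cal X$ of $\gg P^s$ integral points in $[-P,P]^s$ such that $\B F(\B x)=\B F(\B x')$ has $O(P^{2s-K})$ solutions with $\B x,\B x'\in\cal X$. In particular, $\B F$ takes $\gg P^K$ distinct values on $\cal X$.
\end{thm}

The last assertion is false for $s<K$, so here the number of variables is best possible apart from the term $w$. Theorem \ref{main} has three limitations. It gives a lower bound and not an asymptotic formula. It assumes local solubility. Finally, we have not removed the term $2w$, so for systems with few equations the earlier results remain stronger.

The main new tool is Proposition \ref{expand}, a lower bound for the sum of an arbitrary finite set and the curve $(x^l)_{l\in L}$. It has the shape of Pl\"unnecke's inequality \cite{Pl} for a basis of order slightly less than $\sum_{l\in L}l$. We prove it by removing a prime factor $p$ from $x$, as in Vaughan's iterative method \cite{V} and in \cite{CD}. If the set is badly distributed modulo powers of $p$, this causes a loss, but then $p$ can be partly recognised from the sum, and the two effects balance. For this we must know that the sum is well distributed modulo powers of most other primes. With only one degree that is immediate. With several degrees the curve is a thin set of residues, and we argue instead that bad distribution would reveal information about $x$ modulo many primes, more than Gallagher's larger sieve \cite{G} allows. In \S\ref{iter} the proposition is used to trade equations for variables, in the spirit of \cite{BW,B}.

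A statement containing $\eps$ is asserted for every $\eps>0$. Implied constants may depend on the system and on $\eps$, but not on $P$, which is large. The letter $p$ denotes a prime. We write $\T=\R/\Z$ and $e(z)=e^{2\pi iz}$, and $\oint$ is the integral over a torus. For a function $\nu$ on a lattice we put $\widehat\nu(\ba)=\sum_{\B z}\nu(\B z)e(\ba\cdot\B z)$, and $\pi\nu$ is the push-forward of $\nu$ under a map $\pi$.

\section{Exponential sums and auxiliary mean values}

For a non-empty set $L\subseteq\{1,\dots,k\}$ we always write
\begin{align*}
 t=|L|,\qquad \ell=\max L,\qquad \kappa=\sum_{l\in L}l,\qquad \phi(x)=(x^l)_{l\in L}.
\end{align*}
We call $L$ \emph{initial} if $\ell=t$. A vector $\bg$ indexed by $L$ is extended by zeros when necessary, and $m\circ\bg$ denotes $(m^l\gamma_l)_l$. With $\Phi_{\bg}(x)=\gamma_1x+\dots+\gamma_kx^k$, put
\begin{align*}
 f(\bg)=\sum_{0<|x|\le P}e(\Phi_{\bg}(x)),\quad S(\bt)=\frac1q\sum_{x=1}^qe(\Phi_{\bt}(x)),\quad v(\bb)=\frac12\int_{-1}^1e(\Phi_{\bb}(x))\D x,
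\end{align*}
where $q$ is a common denominator of $\bt\in(\Q/\Z)^k$. Let $\F M(Q;X)$ be the set of $\bg\in\T^k$ for which there are integers $1\le q\le Q$ and $a_l$ with $|\gamma_l-a_l/q|\le QX^{-l}$ for all $l$. Write $\F M(Q)=\F M(Q;P)$. By \cite[Theorem 1.6]{W12}, for fixed $0<\delta\le1$ one has
\begin{align}\label{weyl}
 \sum_{0<|x|\le X}e(\Phi_{\bg}(x))\ll X^{1-\delta/(5k^2)}\qquad(\bg\notin\F M(X^\delta;X)).
\end{align}

Like the roots in \cite{CD,Dav}, our variables are products of many primes and a short free factor. Put $\tau=1/(6k^2)$, and fix an integer $n$ so large that
\begin{align}\label{xi}
 \xi=\frac{4k_*}{n+4k_*}\le\frac{\tau}{6K}.
\end{align}
Put $R=P^{1/(n+4k_*)}$ and $P_0=R^{4k_*}=P^\xi$, and let $\cal P$ be the set of primes in $(R,R^{1+1/n}]$. Choose $p_1,\dots,p_n\in\cal P$ independently, with probabilities proportional to $1/p$. Then choose $y$ uniformly among the integers with $0<|y|\le P/(p_1\cdots p_n)$. Let $\mu$ be the law of $p_1\cdots p_ny$. The sum of $1/p$ over $\cal P$ is $\asymp1$, and an integer has $O(1)$ such factorisations. Hence
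\begin{align}\label{flat}
 \mu(x)\asymp1/P\quad\text{whenever }\mu(x)\ne0.
\end{align}
Define $g(\bg)=\sum_x\mu(x)e(\Phi_{\bg}(x))$.

\begin{lem}\label{g}
Let $Q\le R$ be a fixed positive power of $P$. If $\bg\notin\F M(Q)$, then $g(\bg)\ll Q^{-\tau}$. If $\bt$ has denominator at most $Q$ and $\bb\ll Q$, then
\begin{align*}
 g(\bt+P^{-1}\circ\bb)=S(\bt)v(\bb)+O(Q^2/R).
\end{align*}
\end{lem}

\begin{proof}
For the second claim, fix the primes $p_i$. They are coprime to the denominator $q$ of $\bt$, and it suffices to sort $y$ into classes modulo $q$.

For the first claim, let $g_i(\bg;X)$ be the analogue of $g$ with $i$ primes and with $X$ in place of $P$. Then $g_i(\bg;X)$ is an average over $p$ of $g_{i-1}(p\circ\bg;X/p)$. All the lengths that occur satisfy $X\ge P_0/R\ge R^{11}$. Suppose that $p\circ\bg\in\F M(Q;X/p)$ for two distinct primes $p,p'\in\cal P$. Then $\gamma_l$ lies within $QX^{-l}$ of fractions with denominators $qp^l$ and $q'p'^l$, where $q,q'\le Q$. Since $2Q^3R^{4l}<X^l$, these fractions are equal. Their reduced denominator therefore divides $(q,q')$, and so $\bg\in\F M(Q;X)$.

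Thus if $\bg\notin\F M(Q)$, then at each of the $n$ stages at most one prime leads to a major arc. These primes contribute $O(1/R)$. At the last stage $P_0^{11/12}\le X\le P_0$, and we apply \eqref{weyl} with $\delta$ defined by $P_0^\delta=Q$.
\end{proof}

Let $\T_p\cong\Q_p/\Z_p$ be the group of elements of $\T$ whose order is a power of $p$.

\begin{lem}\label{local}
For every $L$ one has
\begin{align*}
 \sum_{\bt\in\T_p^L}|S(\bt)|^{2\kappa}=1+O(1/p)\qquad\text{and}\qquad\int_{\R^L}|v(\bb)|^{2\kappa}\D\bb<\infty.
\end{align*}
\end{lem}

\begin{proof}
The matrix with entries $l(l-1)\cdots(l-i+1)$, where $l\in L$ and $1\le i\le t$, is non-singular. So for $\frac12\le|x|\le1$, one of the first $t$ derivatives of $\Phi_{\bb}$ is $\gg|\bb|$. By van der Corput's lemma, the part $v^*$ of $v$ coming from this range is $O((1+|\bb|)^{-1/t})$. As $2\kappa\ge t(t+1)$, it lies in $L^{2\kappa}(\R^L)$. Now $v(\bb)=\sum_{i\ge0}2^{-i}v^*(2^{-i}\circ\bb)$, and the $i$th term has norm $2^{-i/2}\|v^*\|_{2\kappa}$. This proves the second claim.

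The first claim is trivial for $L=\{1\}$, so assume $\kappa\ge t+1$. Write $S$ as an integral over $\Z_p$, and let $S^*$ be the part coming from the units. Then $S(\bt)=\sum_{i\ge0}p^{-i}S^*(p^i\circ\bt)$, and the $i$th term has norm $p^{-i/2}\|S^*\|_{2\kappa}$. It therefore suffices to show that $\sum_{\bt\ne\B0}|S^*(\bt)|^{2\kappa}\ll1/p$. By orthogonality, the sum of $|S^*(\bt)|^2$ over the $\bt$ of order $p^h$ is $O(p^{(t-1)h})$. For $h=1$ Weil's bound gives $S^*(\bt)\ll p^{-1/2}$, so these $\bt$ contribute $O(p^{t-\kappa})$.

Let $h\ge2$, and put $j=\lceil(h-1)/t\rceil$. We claim that $S^*(\bt)\ll p^{-j}$. Lift $\bt$ to $\Q_p^L$ and write $\Phi=\Phi_{\bt}$. For a unit $x$, let $d$ be the minimum of $1$ and the distances from $x$ to the roots of $\Phi'$ in $\overline\Q_p$. If $d>0$, then factorising $\Phi'$ gives
\begin{align*}
 |\Phi^{(i)}(x)/(i-1)!|_p\le|\Phi'(x)|_p\,d^{1-i}\qquad(i\ge1).
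\end{align*}
Hence the following two statements hold with a constant $1\ll c\le1$, which equals $1$ for large $p$. First, $|\Phi'(x)|_p\ge cp^hd^{t-1}$, by the non-singularity of the matrix above. Secondly, $u\mapsto(\Phi(x+u)-\Phi(x))/\Phi'(x)$ is an isometry of the ball $|u|_p<cd$ onto itself. This ball has radius at least $cd/p$, and $d$ is constant on its translate by $x$. So the integral of $e(\Phi)$ over that translate vanishes if $c^2p^{h-1}d^t>1$. The remaining $x$ have $d\le c^{-2/t}p^{-(h-1)/t}$ and form a set of measure $O(p^{-j})$. This proves the claim.

Since $h\le jt+1$, the $\bt$ of order $p^h$ contribute $O(p^{(t-1)(jt+1)-(2\kappa-2)j})$. The exponent is at most $-2j$ if $t=1$, and at most $(t-1)(1-2j)\le-j$ if $t\ge2$. Summing over $h$ completes the proof.
\end{proof}

From now on all systems are highly non-singular, and their total degree is at most that used in \eqref{xi}. We call $(s,\B r)$ the \emph{format} of \eqref{sys}, and write $\Z^{\B r}=\bigoplus_l\Z^{r_l}$. Let $\rho$ be the law of $\B F(\B x)$ when the $x_j$ are independent with law $\mu$.

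Take $L=\{l:r_l>0\}$, and let $\B c_j^{(l)}$ be the $j$th column of $(c^{(l)}_{i,j})$. Define the injection $\iota_j:\Z^L\to\Z^{\B r}$ by $\iota_j\B u=(u_l\B c^{(l)}_j)_l$, and let $\bg_j$ be its transpose. Thus
\begin{align*}
 \B F(\B x)=\sum_j\iota_j\phi(x_j)\qquad\text{and}\qquad\widehat\rho(\ba)=\prod_jg(\bg_j(\ba)).
\end{align*}
Put $r_l'=\max\{r_l-1,0\}$. Eliminating $x_j$ by integral row operations gives a linear map $\pi_j:\Z^{\B r}\to\Z^{\B r'}$ of full rank with $\pi_j\iota_j=0$. The system $\pi_j\B F$ in the remaining variables is highly non-singular and has total degree $K-\kappa$.

Suppose more generally that $\iota:\Z^d\to\Z^{\B r}$ is an injective linear map and that $\pi\iota=0$. For a finitely supported $\nu\ge0$ and a bounded function $\Theta\ge0$ on $\T^d$ we have
\begin{align}\label{fibre}
 \oint|\widehat\nu(\ba)|^2\Theta(\iota^T\ba)\D\ba\le\|\pi\nu\|_2^2\oint\Theta.
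\end{align}
Indeed, the Fourier coefficients of $\Theta(\iota^T\ba)$ vanish off $\iota\Z^d$ and are bounded by $\oint\Theta$.

\begin{lem}\label{block}
Let $J$ be a set of $\kappa$ indices, and let $\rho_J$ be the law of $\sum_{j\in J}\iota_j\phi(x_j)$. For every finitely supported $\nu\ge0$ on $\Z^{\B r}$,
\begin{align*}
 \|\nu*\rho_J\|_2^2\ll P^{\eps-\kappa}\max_{j\in J}\|\pi_j\nu\|_2^2+P^{-\tau/2}\|\nu\|_2^2.
\end{align*}
If $L$ is initial, the last term may be omitted.
\end{lem}

\begin{proof}
By \eqref{flat}, Parseval's identity and H\"older's inequality, the left hand side is
\begin{align*}
 \ll P^{-2\kappa}\max_{j\in J}\oint|\widehat\nu(\ba)|^2|f(\bg_j(\ba))|^{2\kappa}\D\ba.
\end{align*}
If $L$ is initial, then $\int_{\T^L}|f|^{2\kappa}\ll P^{\kappa+\eps}$ by Vinogradov's mean value theorem \cite{BDG,W19}, and we apply \eqref{fibre}.

In general, put $Q=P^{1/4}$. Off $\F M(Q)$ we have $f\ll P^{1-\tau/4}$ by \eqref{weyl}, which gives the last term. On $\F M(Q)$ we have $f(\bt+P^{-1}\circ\bb)=2PS(\bt)v(\bb)+O(Q^2)$. Since $S$ is multiplicative over the primary components of $\bt$, Lemma \ref{local} gives
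\begin{align*}
 \int_{\F M(Q)\cap\T^L}|f|^{2\kappa}\ll P^\kappa\prod_{p\le Q}(1+O(1/p))+Q^{4\kappa+2t+1}P^{-\kappa}\ll P^{\kappa+\eps}.
\end{align*}
We again conclude by \eqref{fibre}.
\end{proof}

\section{Expansion}

In this section $L$ is not initial, and $\lambda=\kappa-\frac12$. Let $\cal A_i(X)$ be the set of integers $0<|x|\le X$ that are divisible by a product of $i$ primes from $\cal P$. We call a pair $(\B y,x)\in\Z^L\times\Z$ an \emph{edge}, with \emph{origin} $\B y$ and \emph{endpoint} $\B y+\phi(x)$.

\begin{prop}\label{expand}
There is a constant $A=A(k,n)$ with the following property. Let $0\le i\le n$, $1\le X\le R^iP_0$ and $0<\beta\le1$. Let $B,B'\subset\Z^L$, where $B$ has $b\ge1$ elements and diameter at most $P^{k+1}$. If at least $\beta bX$ edges in $B\times\cal A_i(X)$ have their endpoint in $B'$, then
\begin{align*}
 |B'|\gg P^{-\eps}\beta^A\min\big\{bX,\ b^{1-1/\lambda}(X/P_0)^{\kappa/\lambda}\big\}.
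\end{align*}
\end{prop}

The proof rests on two lemmas about the groups $G_p=\prod_{l\in L}\Z/p^l\Z$. The first counts alternating paths, as in Christ's method of refinements \cite{Ch}. We write $\En$ for Shannon entropy.

\begin{lem}\label{entropy}
Let $p>k$ and $1\le V\le p/\log p$. Let $(\B y,x)$ be a random element of $G_p\times(\Z/p^\ell\Z)^\times$, and put $\B z=\B y+\phi(x)$. Suppose that, given $\B y$, each value of $x$ has probability at most $V/p^\ell$. Suppose also that, given $\B z$, each value of $x\bmod p$ has probability at most $V/p$. Then
\begin{align*}
 \En(\B z)\ge\kappa\log p-(\kappa-1)\log V-O(1).
\end{align*}
\end{lem}

\begin{proof}
In this proof a subscript $j$ on $x$, $\B y$ or $\B z$ denotes reduction modulo $p^j$. Put $D_j=\log p-\En(x_j\mid\B y,x_{j-1})$, so that $D_j\ge0$ and $D_1+\dots+D_\ell\le\log V$. Let $t_j$ be the number of $l\in L$ with $l\ge j$. We shall show for $1\le j\le\ell$ that
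\begin{align}\label{digit}
 \En(\B z_j\mid\B z_{j-1})\ge t_j(\log p-D_j)-(t_j-1)\log V-O(1).
\end{align}
Since $\sum t_j=\kappa$ and $t_j\le t$, summing gives $\En(\B z)\ge\kappa\log p-(t+\kappa-\ell)\log V-O(1)$. As $\ell>t$, this suffices.

For $a\in\mathbb F_p^\times$ put $\B v(a)=(la^{l-1})_{l\in L,\,l\ge j}\in\mathbb F_p^{t_j}$. This vector is non-zero, and a proper subspace contains it for fewer than $k$ values of $a$. Suppose that $a_1,\dots,a_{t_j}$ are chosen in turn, each with conditional probabilities at most $V/p$. Then the vectors $\B v(a_i)$ are independent outside an event of probability $O(1/\log p)$. All our random variables take $p^{O(1)}$ values, so such an event accounts for only $O(1)$ in the entropy bounds below.

Let $j=1$. Consider the walk of $t$ steps $\B w_0,\dots,\B w_t$ whose terms alternately have the laws of $\B y_1$ and $\B z_1$, ending with that of $\B z_1$. At a value of $\B y_1$ we draw $a_i$ from the conditional law of $x_1$ and add $\phi(a_i)$. At a value of $\B z_1$ we draw $a_i$ from the conditional law of $x_1$ and subtract $\phi(a_i)$. Then
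\begin{align*}
 \En(a_1,\dots,a_t\mid\B w_0)\ge\lceil t/2\rceil(\log p-D_1)+\lfloor t/2\rfloor\log(p/V).
\end{align*}
By B\'ezout's theorem, the system $\B w_t-\B w_0=\sum\pm\phi(a_i)$ has $O(1)$ solutions with the $\B v(a_i)$ independent. So the left hand side is at most $\En(\B z_1)+O(1)$, and \eqref{digit} follows.

Now let $j\ge2$ and write $d=t_j$. Changing the last digit of $x_j$ moves $\B z_j$ along the line $\B z_j+p^{j-1}\mathbb F_p\B v(x_1)$. Let $\Lambda$ be this line together with the label $x_1$. It is determined by $(\B y,x_{j-1})$, and given these, $\B z_j$ determines $x_j$. Hence
\begin{align*}
 \En(\B z_j\mid\Lambda)\ge\log p-D_j,\qquad \En(\Lambda\mid\B z_j)=\En(x_1\mid\B z_j)\ge\log(p/V).
\end{align*}
Form the Markov chain $\B w_0,\Lambda_1,\B w_1,\dots,\Lambda_d,\B w_d$ in which each point and each adjacent line have the joint law of $\B z_j$ and $\Lambda$. Given $\B w_0$ and $\Lambda_1$, the chain has entropy at least
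\begin{align*}
 d(\log p-D_j)+(d-1)\log(p/V).
\end{align*}
Let $a_i$ be the label of $\Lambda_i$. If the $\B v(a_i)$ are independent, the chain is determined by $\B w_0$, $\B w_d$ and the labels. The same entropy is therefore at most
\begin{align*}
 (d-1)\log p+\En(\B w_d\mid\B w_0)+O(1).
\end{align*}
Finally $\B w_d\equiv\B w_0\pmod{p^{j-1}}$, so $\En(\B w_d\mid\B w_0)\le\En(\B z_j\mid\B z_{j-1})$. This proves \eqref{digit}.
\end{proof}

The second lemma says that endpoints with many representations are well distributed in $G_p$ for most $p$.

\begin{lem}\label{sieve}
Let $R\le U\le R^2$ and $U^\kappa\le X\le P$. Let $\cal T$ be a set of edges $(\B y,x)$ with $\B y\in B$ and $0<|x|\le X$, each of whose endpoints is shared by at least $U$ edges of $\cal T$. For each prime $p\in(U,2U]$ let $E_p\subseteq G_p$ have at most $m$ elements, and let $N_p$ be the number of edges of $\cal T$ whose endpoint reduces into $E_p$. If
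\begin{align*}
 M=U(m/U^\kappa)^{1/\lambda}\ge U^{1/(4\kappa)},
\end{align*}
then $\sum_pN_p\ll M|B|X$.
\end{lem}

\begin{proof}
Put $M'=CM$ with a large constant $C$. We may assume that $M'\le U$. Let $\cal T_{\B z}$ be the set of $x$ for which $(\B z-\phi(x),x)\in\cal T$. Call an edge $(\B y,x)$ with endpoint $\B z$ \emph{heavy at $p$} if $p\mid x$, or if more than $|\cal T_{\B z}|/M'$ elements of $\cal T_{\B z}$ are congruent to $x$ modulo $p$. A non-zero integer of size $P^{O(1)}$ has $O(1)$ prime factors exceeding $R$. Hence, as in the larger sieve,
\begin{align*}
 \sum_{U<p\le2U}\#\{x'\in\cal T_{\B z}:x'\equiv x\ (\mathrm{mod}\ p)\}\le U+O(|\cal T_{\B z}|)\ll|\cal T_{\B z}|.
\end{align*}
Thus each edge is heavy at $O(M')$ primes. The primes for which at least half of the $N_p$ edges are heavy therefore contribute $O(M'|B|X)$.

It suffices to show that $N_p\le(M'/U)|B|X$ for each other prime. Suppose not, and start from those of the $N_p$ edges that are not heavy at $p$. Repeatedly delete all edges at an origin that has fewer than $N_p/(8|B|)$ edges left, or at an endpoint $\B z$ that has fewer than $|\cal T_{\B z}|/8$ left. Each kind of deletion removes at most $N_p/8$ edges in all, so some edges survive.

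Choose a surviving edge uniformly at random. Since $p^\ell\ll X$, a class modulo $p^\ell$ contains $O(X/p^\ell)$ values of $x$. Given the origin, it therefore has probability $O(U/(M'p^\ell))$. Given the endpoint, a class modulo $p$ has probability at most $8/M'$. These bounds persist if we condition only on the images in $G_p$. Hence Lemma \ref{entropy} applies with $V\asymp U/M'$, and gives
\begin{align*}
 m\ge|E_p|\gg U^\kappa(M'/U)^{\kappa-1}\ge U^\kappa(M'/U)^\lambda=C^\lambda m.
\end{align*}
The implied constant is independent of $C$, so this is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{expand}]
We use induction on $i$. Put $\Omega=P^\eps/\beta$, and write $Y\lessapprox Z$ if $Y\ll\Omega^{O(1)}Z$, where the exponent depends only on $k$ and $n$. A point is the endpoint of at most $2X$ edges, so $|B'|\ge\beta b/2$. This settles the case $X\le P_0$, and in particular the case $i=0$. It also allows us to assume that $\Omega$ is at most a small fixed power of $P$.

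Suppose next that $b\le X$. As $L$ contains some $l\ge2$, a divisor estimate shows that $\phi(x)-\phi(x')=\B h$ has $O(P^\eps)$ solutions for each $\B h\ne\B0$. So there are $O(bX+P^\eps b^2)$ pairs of edges with a common endpoint, and Cauchy's inequality gives $|B'|\gtrapprox bX$.

We may now assume that $b>X>P_0$, and we shall prove that
\begin{align}\label{goal}
 |B'|\gtrapprox b^{1-1/\lambda}(X/P_0)^{\kappa/\lambda}.
\end{align}
For each $x\in\cal A_i(X)$ fix a factorisation $x=pu$ with $p\in\cal P$ and $u\in\cal A_{i-1}(X/p)$. Let $b_p(\B y)$ be the number of elements of $B$ with the same image in $G_p$ as $\B y$. By the pigeonhole principle there are numbers $U\in[R,R^2]$ and $m$, and a set $\cal T$ of $\gtrapprox bX$ of our edges $(\B y,pu)$, all satisfying
\begin{align*}
 U<p\le2U\qquad\text{and}\qquad b/m<b_p(\B y)\le2b/m.
\end{align*}
Note that $U^{2\kappa}\le P_0<X$. These edges involve $\gtrapprox bU$ pairs $(\B y,p)$. On the other hand, summing over all $\B y\in B$ and $U<p\le2U$, we have
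\begin{align*}
 \sum b_p(\B y)\ll Ub+b^2\ll b^2\qquad\text{and}\qquad\sum b_p(\B y)^{-1}\le\sum_p|G_p|\ll U^{\kappa+1}.
\end{align*}
The first bound holds because two distinct points of $B$ are congruent modulo $O(1)$ of these primes. It follows that
\begin{align}\label{m}
 U\lessapprox m\lessapprox U^\kappa.
\end{align}

If at least half of the edges of $\cal T$ end at points shared by fewer than $U$ of them, then $|B'|\gtrapprox bX/U$. This implies \eqref{goal}, because $\kappa/\lambda=1+1/(2\lambda)$ and $b>X\ge U^\lambda X^{1/2}$. Otherwise we discard those edges.

Let $E_p$ be the set of classes in $G_p$ that contain more than $b/m$ but at most $2b/m$ points of $B$. Then $|E_p|\le m$. By \eqref{m}, the number $M=U(m/U^\kappa)^{1/\lambda}$ satisfies $M\gtrapprox U^{1/(2\lambda)}$, so Lemma \ref{sieve} applies. After discarding at most half of the remaining edges, we may suppose that every endpoint reduces into $E_p$ for $\lessapprox M$ primes $p\in(U,2U]$.

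For $c\in E_p$, let $B_{p,c}$ be the set of points of $B$ in the class $c$, and let $B'_{p,c}$ be the set of remaining endpoints in that class. Then
\begin{align}\label{overlap}
 \sum_p\sum_{c\in E_p}|B'_{p,c}|\lessapprox M|B'|.
\end{align}
Since $\phi(pu)=p\circ\phi(u)$ vanishes in $G_p$, each remaining edge $(\B y,pu)$ leads from some $B_{p,c}$ to $B'_{p,c}$. There are at most $Um$ pairs $(p,c)$, and each carries $O(bX/(mU))$ such edges. Hence $\gtrapprox Um$ of the pairs carry $\gtrapprox bX/(mU)$ edges each.

For such a pair, translate $c$ to zero and divide the $l$th coordinate by $p^l$. The inductive hypothesis, with $X/p$ in place of $X$, yields
\begin{align*}
 |B'_{p,c}|\gtrapprox\min\Big\{\frac bm\cdot\frac XU,\ \Big(\frac bm\Big)^{1-1/\lambda}\Big(\frac X{UP_0}\Big)^{\kappa/\lambda}\Big\}.
\end{align*}
By \eqref{m} we have $b/m\gtrapprox X/U^\kappa\ge X^{1/2}$, so the second term is $\lessapprox$ the first. The left hand side of \eqref{overlap} is therefore
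\begin{align*}
 \gtrapprox Um\Big(\frac bm\Big)^{1-1/\lambda}\Big(\frac X{UP_0}\Big)^{\kappa/\lambda}=Mb^{1-1/\lambda}(X/P_0)^{\kappa/\lambda}.
\end{align*}
Cancelling $M$ gives \eqref{goal}.
\end{proof}

\section{The iteration}\label{iter}

Call a real number $\omega$ \emph{admissible} for the format $(s,\B r)$ if, for every system of this format and every $\eta>0$, there is a $\delta>0$ such that
\begin{align*}
 \rho(\cal S)\ll P^{-\delta}\qquad\text{for all }\cal S\subset\Z^{\B r}\text{ with }|\cal S|\le P^{\omega-\eta}.
\end{align*}
Then the points $\B z$ with $\rho(\B z)>P^{\eta-\omega}$ have total mass $O(P^{-\delta})$. Every $\omega\le0$ is admissible, and so is every number below an admissible one. We again take $L=\{l:r_l>0\}$.

\begin{lem}\label{step}
Let $\B r\ne\B0$. Suppose that $\omega$ is admissible for $(s,\B r)$ and that $\omega'$ is admissible for $(s,\B r')$. If $L$ is initial, then $\omega'+\kappa$ is admissible for $(s+\kappa,\B r)$. Otherwise
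\begin{align*}
 \omega''=\min\Big\{\omega+1,\ \Big(1-\frac1\lambda\Big)\omega+\frac{\omega'+(1-\xi)\kappa}\lambda\Big\}
\end{align*}
is admissible for $(s+1,\B r)$.
\end{lem}

\begin{proof}
Fix $\eta>0$, and let $\rho_0$ be the law of the contribution of the first $s$ variables.

Suppose that $L$ is initial, and let $J$ be the set of the last $\kappa$ indices. Obtain $\nu$ from $\rho_0$ by deleting, for each $j\in J$, the fibres of $\pi_j$ whose mass exceeds $P^{\eta-\omega'}$. This removes mass $O(P^{-\delta})$ for some $\delta>0$, and leaves $\|\pi_j\nu\|_2^2\le P^{\eta-\omega'}$. By Lemma \ref{block} and Cauchy's inequality,
\begin{align*}
 \rho(\cal S)\ll P^{-\delta}+\big(|\cal S|P^{\eta+\eps-\omega'-\kappa}\big)^{1/2}.
\end{align*}
As $\eta$ is arbitrary, the first claim follows.

Now suppose that $L$ is not initial. Let $\delta$ be small in terms of $\eta$, and let $\rho(\cal S)\ge P^{-\delta}$. It suffices to show that $|\cal S|\ge P^{\omega''-2\eta}$. Write $\iota=\iota_{s+1}$. Each coset of $\iota\Z^L$ lies in a fibre of $\pi_{s+1}$. Discard the points with $\rho_0$-mass exceeding $P^{\eta-\omega}$ and the cosets with mass exceeding $P^{\eta-\omega'}$. Their total mass is $o(P^{-\delta})$.

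The positive values of $\rho_0$ are at least $P^{-O(1)}$. We may thus split the rest of its support into $O(\log^2P)$ sets $\cal Y$ with the following properties: $\rho_0\asymp\varrho$ on $\cal Y$, and every coset that meets $\cal Y$ does so in $\asymp b$ points. Here $\varrho$ and $b$ depend on $\cal Y$ and satisfy
\begin{align}\label{sizes}
 \varrho\ll P^{\eta-\omega},\qquad b\varrho\ll P^{\eta-\omega'}.
\end{align}
By \eqref{flat}, for one of these sets there are $\gg P^{1-2\delta}/\varrho$ pairs $(\B y,x)\in\cal Y\times\cal A_n(P)$ with $\B y+\iota\phi(x)\in\cal S$. The set $\cal Y$ meets $O(1/(b\varrho))$ cosets, and each carries $O(bP)$ pairs. So $\gg P^{-2\delta}/(b\varrho)$ cosets carry $\gg bP^{1-2\delta}$ pairs each. Applying Proposition \ref{expand} in each of them, with $i=n$ and $X=P$, we obtain
\begin{align*}
 |\cal S|\gg P^{-\eps-2(A+1)\delta}\min\big\{P\varrho^{-1},\ \varrho^{-(1-1/\lambda)}(b\varrho)^{-1/\lambda}P^{(1-\xi)\kappa/\lambda}\big\}.
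\end{align*}
By \eqref{sizes} the minimum is $\gg P^{\omega''-\eta}$, as required.
\end{proof}

The fact that $\lambda$ is strictly smaller than $\kappa$ keeps the total loss in this recursion bounded. Put $W=k_*^2$, and define $\psi(u)=We^{u/W}$ for $u\le0$ and $\psi(u)=W+u$ for $u\ge0$.

\begin{lem}\label{wave}
The number $(1-\xi)K-\psi(K-s)$ is admissible for $(s,\B r)$.
\end{lem}

\begin{proof}
We use induction on $s$, for all $\B r$ at once. Since $\psi(u)\ge\max\{0,W+u\}$, the number in question is at most $0$ when $s\le W$ or $\B r=\B0$. In the other cases, if $L$ is initial, we apply Lemma \ref{step} to the format $(s-\kappa,\B r')$, for which $K-s$ has the same value.

Suppose that $L$ is not initial. To pass from $s$ to $s+1$ by Lemma \ref{step}, we need two inequalities for $u=K-s$ and $\Delta=\psi(u)-\psi(u-1)$, namely
\begin{align*}
 \Delta\le1\qquad\text{and}\qquad\lambda\Delta\le\psi(u)-\psi(u-\kappa).
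\end{align*}
Both follow from $\psi'(u)=\min\{1,e^{u/W}\}$. The first is clear, and for the second we have
\begin{align*}
 \psi(u)-\psi(u-\kappa)\ge\Delta\sum_{i=0}^{\kappa-1}e^{-i/W}\ge\Delta\Big(\kappa-\frac{\kappa^2}{2W}\Big)\ge\lambda\Delta.
\end{align*}
This completes the induction.
\end{proof}

We can now prove our central mean value estimate. For a set $\cal G$ of tuples $\B x$, let $\rho_{\cal G}(\B z)$ be the probability that $\B x\in\cal G$ and $\B F(\B x)=\B z$.

\begin{thm}\label{mean}
Suppose that $s\ge K+w-1$. Then there are a number $\delta_0>0$ and a set $\cal G$ of probability $1-O(P^{-\delta_0})$, both independent of $\eps$, such that
\begin{align*}
 \|\rho_{\cal G}\|_2^2\ll P^{\eps-K}.
\end{align*}
\end{thm}

\begin{proof}
We use induction on $K$, the case $K=0$ being trivial. Let $J$ be the set of the last $\kappa$ indices, and let $\B F_0$ be the contribution of the other variables. There are at least $K+2k_*^2\log(6kk_*)$ of these, and so $\psi(K-s+\kappa)\le1/(36k^2)=\tau/6$. By \eqref{xi} and Lemma \ref{wave}, the number $K-\tau/3$ is admissible for $(s-\kappa,\B r)$. Thus, after removing a set of tuples whose probability is at most a negative power of $P$, every value of $\B F_0$ has mass at most $P^{\tau/2-K}$.

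For each $j\in J$, the system $\pi_j\B F_0$ has $s-\kappa$ variables and total degree $K-\kappa$. We also remove the exceptional tuples that the inductive hypothesis supplies for these systems. What remains of the law of $\B F_0$ is a function $\nu$ with
\begin{align*}
 \|\nu\|_2^2\le P^{\tau/2-K}\qquad\text{and}\qquad\|\pi_j\nu\|_2^2\ll P^{\eps+\kappa-K}\quad(j\in J).
\end{align*}
Leave the variables in $J$ unrestricted, and apply Lemma \ref{block}.
\end{proof}

\section{The Hardy--Littlewood method}

Put $r=\max r_l$. For $1\le i\le r$, let $L_i=\{l:r_l\ge i\}$ and $\kappa_i=\sum_{l\in L_i}l$, so that $\kappa_1+\dots+\kappa_r=K$. Define
\begin{align*}
 \B S(\bt)=\prod_{j=1}^sS(\bg_j(\bt))\qquad\text{and}\qquad\B V(\bb)=\prod_{j=1}^sv(\bg_j(\bb)).
\end{align*}
We first treat these products by a disentangling argument of the kind used in \cite{BP}.

\begin{lem}\label{series}
If $s\ge K+1$, then $\B S\in\ell^2((\Q/\Z)^{\B r})$ and $\B V\in L^2(\R^{\B r})$.
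\end{lem}

\begin{proof}
We claim that for any set $J$ of $K$ indices,
\begin{align}\label{Kcols}
 \sum_{\bt\in\T_p^{\B r}}\prod_{j\in J}|S(\bg_j(\bt))|^2\le1+O(1/p).
\end{align}
Split $J$ into blocks of sizes $\kappa_1,\dots,\kappa_r$. By the inequality of arithmetic and geometric means, the product is at most an average of products $\prod_i|S(\bg_{j_i})|^{2\kappa_i}$ with distinct indices $j_1,\dots,j_r$.

Take as new variables the coordinates of $\bg_{j_i}$ indexed by $L_i$, for $1\le i\le r$. In each degree this substitution is surjective with a kernel of bounded size, which is trivial for large $p$. We fix a section in each degree and treat each element of the kernel separately. The coordinates of $\bg_{j_i}$ outside $L_i$ then depend only on the new variables belonging to $j_1,\dots,j_{i-1}$. We sum for $i=r,\dots,1$ in turn. By orthogonality, each sum is largest when the coordinates outside $L_i$ vanish, so Lemma \ref{local} gives \eqref{Kcols}. The same argument, with Plancherel's theorem in place of orthogonality, shows that $\B V\in L^2$.

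If $p$ is large and $\bt\in\T_p^{\B r}$ is non-zero, then $\bg_j(\bt)\ne\B0$ for some $j$. Lemma \ref{local} with $L=\{1,\dots,k\}$ then gives $|S(\bg_j(\bt))|^2\ll p^{-1/k_*}$. Applying \eqref{Kcols} to $K$ other indices, we find that the sum of $|\B S|^2$ over $\T_p^{\B r}$ is $1+O(p^{-1-1/k_*})$. The lemma follows by multiplicativity.
\end{proof}

Let $\F N(Q)\subset\T^{\B r}$ be the set of points $\bt+P^{-1}\circ\bb$ for which $\bt$ has denominator at most $Q$ and $\|\bb\|_\infty\le Q$. Its measure is $O(Q^{2K+1}P^{-K})$. If $Q$ is a sufficiently small fixed power of $P$, these arcs are disjoint, and on them Lemma \ref{g} gives
\begin{align}\label{major}
 \widehat\rho(\bt+P^{-1}\circ\bb)=\B S(\bt)\B V(\bb)+O(Q^{-2K-2}).
\end{align}
The set $\cal G$ in Theorem \ref{mean} is not a product, so we cannot apply Weyl estimates to $\rho_{\cal G}$. We therefore dissect one linear form at a time, and use the theorem only for the variables not yet involved.

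\begin{lem}\label{approx}
Let $s\ge K+w$, and let $\delta>0$ be sufficiently small. There are a set $\cal Z\subset\Z^{\B r}$ and a function $\chi:\T^{\B r}\to[0,1]$, supported in $\F N(P^{2\delta})$ and equal to $1$ on $\F N(\log P)$, with the following property. If $\rho^\sharp$ has Fourier transform $\chi\widehat\rho$, and $\rho^*$ is the restriction of $\rho$ to the complement of $\cal Z$, then
\begin{align*}
 \|\rho^\sharp\|_2^2\ll P^{-K},\qquad\|\rho^*-\rho^\sharp\|_2^2=o(P^{-K}),\qquad\rho(\cal Z)=o(1).
\end{align*}
\end{lem}

\begin{proof}
Put $Q_r=P^\delta$ and $Q_{i-1}=Q_i^{\tau/(4k+2)}$, so that $\prod_{j<i}Q_j^{2k+1}\le Q_i^\tau$. By placing a smooth bump on each arc, choose $\chi_i:\T^k\to[0,1]$ equal to $1$ on $\F M(Q_i)$ and supported in $\F M(2Q_i)$, whose Fourier coefficients have $\ell^1$-norm $O(Q_i^{k+1})$. Put
\begin{align*}
 \chi(\ba)=\prod_{i=1}^r\chi_i(\bg_i(\ba)).
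\end{align*}
The first $r_l$ columns in each degree $l$ form a basis, so $\chi$ has the stated support. It also equals $1$ on $\F N(\log P)$. The bound for $\|\rho^\sharp\|_2$ follows from \eqref{major} and Lemma \ref{series}.

Let $\B F_i$ be the contribution of $x_{i+1},\dots,x_s$, and let $\rho_i$ be its law. Then
\begin{align*}
 (1-\chi)\widehat\rho=\sum_{i=1}^r\Xi_i\widehat\rho_i,\qquad\text{where}\quad\Xi_i=(1-\chi_i(\bg_i))g(\bg_i)\prod_{j<i}\chi_j(\bg_j)g(\bg_j).
\end{align*}
Let $\pi$ be the map that eliminates $x_1,\dots,x_{i-1}$ in succession. The system $\pi\B F_i$ has $s-i$ variables and total degree $K_i=K-\kappa_1-\dots-\kappa_{i-1}\le K-i+1$. By Theorem \ref{mean} there is a function $0\le\nu_i\le\rho_i$ with
\begin{align*}
 \|\rho_i-\nu_i\|_1\ll P^{-\delta_0}\qquad\text{and}\qquad\|\pi\nu_i\|_2^2\ll P^{\eps-K_i}.
\end{align*}
Here $\delta_0>0$ is independent of $\delta$ and $\eps$.

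Lemma \ref{g} gives $\Xi_i\ll Q_i^{-\tau}$. On the support of $\Xi_i$, the coordinates of $\bg_j$ indexed by $L_j$ lie in a set of measure $O(Q_j^{2k+1}P^{-\kappa_j})$ for each $j<i$. We apply \eqref{fibre}, taking for $\iota$ the map with columns $\B c_j^{(l)}$ for $j<i$ and $l\in L_j$. This gives
\begin{align*}
 \oint|\Xi_i\widehat\nu_i|^2\ll Q_i^{-2\tau}P^{\eps-K_i}\prod_{j<i}Q_j^{2k+1}P^{-\kappa_j}\ll Q_i^{-\tau}P^{\eps-K}.
\end{align*}
The Fourier coefficients of $\Xi_i(\widehat\rho_i-\widehat\nu_i)$ have $\ell^1$-norm $O(P^{2(k+1)\delta-\delta_0})$. For small $\delta$ we thus obtain a decomposition
\begin{align*}
 \rho=\rho^\sharp+\rho^\natural+\rho^\flat,\qquad\|\rho^\natural\|_2^2=o(P^{-K}),\qquad\|\rho^\flat\|_1\ll P^{-\delta_0/2}.
\end{align*}

Let $\cal Z$ be the set on which $|\rho^\flat|>P^{-K}$, so that $|\cal Z|\ll P^{K-\delta_0/2}$. The sum of $|\rho^\flat|^2$ off $\cal Z$ is $O(P^{-K-\delta_0/2})$. Moreover, $|\rho^\sharp|$ is bounded by the measure of $\F N(P^{2\delta})$, so the sum of $|\rho^\sharp|^2$ over $\cal Z$ is $o(P^{-K})$ when $\delta$ is small. This proves the second estimate. Finally,
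\begin{align*}
 \rho(\cal Z)\le\|\rho^\flat\|_1+|\cal Z|^{1/2}\|\rho^\sharp+\rho^\natural\|_2=o(1),
\end{align*}
which is the third.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
Let $\cal X$ be the set of $\B x$ with all $\mu(x_j)\ne0$ and $\B F(\B x)\notin\cal Z$. By \eqref{flat} and Lemma \ref{approx} we have $|\cal X|\gg P^s$, and the number of solutions in question is $\ll P^{2s}\|\rho^*\|_2^2\ll P^{2s-K}$. The last assertion follows by Cauchy's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Divide the variables into two sets, each of size at least $K+w$. Apply Lemma \ref{approx} to both, and distinguish the resulting objects by subscripts $\mathrm I$ and $\mathrm{II}$. By \eqref{flat}, positivity and Cauchy's inequality,
\begin{align*}
 P^{-s}N(P)\gg\sum_{\B z}\rho^*_{\mathrm I}(\B z)\rho^*_{\mathrm{II}}(-\B z)=\oint\chi_{\mathrm I}\chi_{\mathrm{II}}\,\widehat\rho+o(P^{-K}).
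\end{align*}
Lemma \ref{series}, applied to the two sets, shows that
\begin{align*}
 \F S=\sum_{\bt\in(\Q/\Z)^{\B r}}\B S(\bt)\qquad\text{and}\qquad\F J=\int_{\R^{\B r}}\B V(\bb)\D\bb
\end{align*}
converge absolutely. By \eqref{major} and dominated convergence, the integral of $\chi_{\mathrm I}\chi_{\mathrm{II}}\widehat\rho$ equals $(\F S\F J+o(1))P^{-K}$.

It remains to see that $\F S\F J>0$. The singular series is an absolutely convergent product of the densities
\begin{align*}
 \lim_{h\to\infty}p^{h(r_1+\dots+r_k-s)}\#\{\B x\bmod p^h:\B F(\B x)\equiv\B0\ (\mathrm{mod}\ p^h)\}.
\end{align*}
Each is positive by Hensel's lemma, since there is a non-singular $p$-adic solution. Next, let $\B x$ be uniformly distributed in $[-1,1]^s$. As $\B V$ is integrable, $\B F(\B x)$ has a continuous density, whose value at $\B0$ is $\F J$. By homogeneity there is a non-singular real solution in $(-1,1)^s$, so the implicit function theorem shows that this density is bounded below near $\B0$ by a positive constant. Hence $\F J>0$, and $N(P)\gg P^{s-K}$.
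\end{proof}

\end{document}
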